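\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\rm(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\FC}{\mathfrak FC_b^\infty}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Essential self-adjointness of the Hamiltonian and of the stochastic quantization operator of the $\exp(\Phi)_2$-quantum field model on the plane\\ in the full $L^1$-regime}
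\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Hamiltonian of the $\exp(\Phi)_2$-model without cutoffs is essentially self-adjoint on the smooth cylinder functions of the time-zero field, for every coupling constant and every charge $|\alpha|<\sqrt{8\pi}$. Thus the law of the time-zero field determines the dynamics. The same proof gives essential self-adjointness of the Dirichlet operator of stochastic quantization with space-time white noise. The main tool is a Hardy type inequality for the Wick exponential. We obtain it by carrying out an interpolation argument of Hoshino, Kawabi and Kusuoka on all scales, uniformly in the boundary condition.
\end{abstract}

\noindent{\bf Keywords:} Dirichlet operator, strong uniqueness, canonical formalism, Gaussian multiplicative chaos.

\section{Introduction}

\subsection{Background}

This paper treats two uniqueness problems for the \emph{$\exp(\Phi)_2$-quantum field model} in infinite volume. The model is the probability measure on $\cS'(\R^2)$ given formally by
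\[
\mu({\rm d}\phi)=\frac1Z\exp\Big(-\lambda\int_{\R^2}\exp^\diamond(\alpha\phi)(z)\dd z\Big)\mu_0({\rm d}\phi).
\]
Here $\mu_0$ is the Gaussian free field with covariance $(1-\triangle)^{-1}$, $\lambda>0$, and $\exp^\diamond$ is the Wick exponential. Exponential interactions go back to H\o egh-Krohn \cite{Hoe71}. Their infinite-volume theory was developed in \cite{AHK74,FP77} in the $L^2$-regime $|\alpha|<\sqrt{4\pi}$. By Kahane's theory \cite{Kah85}, the Wick exponential exists as a nonnegative random measure in the larger $L^1$-regime $|\alpha|<\sqrt{8\pi}$.

The first problem comes from the canonical formalism of Araki \cite{Ara60}, in which the vacuum determines the Hamiltonian $\mathbf H$. If $\nu$ is the law of the field at time zero, the physical Hilbert space should be $L^2(\nu)$, and $\mathbf H$ should be specified by
\begin{equation}\label{araki}
(F,\mathbf HF)_{L^2(\nu)}=\frac12\int\|DF\|_{L^2(\R)}^2\dd\nu
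\end{equation}
for cylinder functions $F$. This formalism was studied for two-dimensional models by Herbst \cite{Her76} and by Albeverio and H\o egh-Krohn \cite{AHK77}. The global Markov property, which identifies the Hilbert space, was proved for exponential interactions in the $L^2$-regime in \cite{Gie83,Zeg84}. However, \eqref{araki} only prescribes a symmetric operator on cylinder functions. The remaining question is whether this operator is essentially self-adjoint. To our knowledge, this has not been settled for an interacting relativistic field without cutoffs.

The second problem is the same question for the generator of the stochastic quantization equation
\begin{equation}\label{sqe}
\partial_s\Phi_s=\tfrac12(\triangle-1)\Phi_s-\tfrac{\alpha\lambda}2\exp^\diamond(\alpha\Phi_s)+\dot W_s,
\end{equation}
where $\dot W$ is a space-time white noise. It is known as the \emph{strong uniqueness} problem; see \cite{Ebe99,AMR15} for surveys. Weak solutions of \eqref{sqe} were constructed in the $L^2$-regime in \cite{AR91}. For $P(\Phi)_2$ in finite volume with a smoothed noise, strong uniqueness was proved in \cite{LR98,DPT00}. With white noise, restricted Markov uniqueness for $P(\Phi)_2$ was obtained in \cite{RZZ17}. Maximal dissipativity for $\Phi^4_2$ was proved on the torus in \cite{DPD20}, and recently on the plane in \cite{Nag26}.

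For the $\exp(\Phi)_2$-model, the best result we know is that of Albeverio, Kawabi, Mihalache and R\"ockner \cite{AKMR}. They work on the torus with the noise $(1-\triangle)^{-\gamma/2}\dot W$, and prove $L^p$-uniqueness for $\alpha^2<4\pi\gamma$ and $p<\frac12(1+4\pi\gamma/\alpha^2)$. These conditions are empty for white noise, which is the case $\gamma=0$.

The purpose of this paper is to solve both problems on the whole plane, for all $\lambda>0$ and all $|\alpha|<\sqrt{8\pi}$. Our starting point is an idea of Hoshino, Kawabi and Kusuoka \cite{HKK}, who solved \eqref{sqe} on the torus in the $L^1$-regime. Beyond the $L^2$-regime the Wick exponential has no second moment under $\mu_0$. They observed that it has one under the interacting measure. Indeed, since it is nonnegative, one can interpolate between a multifractal estimate of order $p<2$ and a bound by the total mass, and the Gibbs weight controls the total mass. They used this to show that the Dirichlet form is closable.

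We prove a local and scale-invariant form of this mechanism. The Gibbs weight bounds the expected mass in the middle of a disc by a constant, whatever the radius and whatever the field outside the disc. This is an analogue of the Keller--Osserman bound \cite{Kel57,Oss57} for $\triangle u=e^u$. Interpolation with the multifractal estimate then makes different scales almost orthogonal, and gives a Hardy type inequality for the Hessian of the interaction. From it we deduce that the Dirichlet operator is dominated by its finite-dimensional projections, uniformly in the dimension, and essential self-adjointness follows. Approximation of the drift by conditional expectations is a known device \cite{RZ92,Ebe99}, as is the use of log-concavity \cite{AKR95}. In our argument the approximation error only has to be bounded. For this reason no spatial weights and no smallness assumptions are needed.

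The paper is organized as follows. Section \ref{sec:main} states the results and Section \ref{sec:not} recalls known facts. Section \ref{sec:meas} constructs $\mu$ and proves its Markov property. Section \ref{sec:KO} proves the estimate under arbitrary boundary conditions, and Section \ref{sec:Hardy} the Hardy type inequality. Section \ref{sec:esa} proves essential self-adjointness of the two Dirichlet operators, and Section \ref{sec:Ham} identifies one of them with the Hamiltonian. The Appendix proves the correlation inequalities in the $L^1$-regime.

\subsection{Statement of the main theorems}\label{sec:main}

By the symmetry $\phi\mapsto-\phi$ we may take $0<\alpha<\sqrt{8\pi}$. Write points of $\R^2$ as $z=(t,x)$, and set
\[
A=1-\triangle,\qquad G=A^{-1},\qquad\omega=(1-\partial_x^2)^{1/2}.
\]
Fix a nonnegative radial function $\eta\in C_c^\infty(B(0,1))$ of integral one, and let $\eta^\varepsilon=\varepsilon^{-2}\eta(\cdot/\varepsilon)$. The Wick exponential is the random measure
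\begin{equation}\label{wick}
M({\rm d}z)=\lim_{\varepsilon\to0}\exp\Big(\alpha\,\eta^\varepsilon*\phi(z)-\frac{\alpha^2}2\E^{\mu_0}\big[(\eta^\varepsilon*\phi(0))^2\big]\Big){\rm d}z,
\end{equation}
and $M(\chi)$ stands for $\int\chi\dd M$. For a bounded Borel set $\Lambda$, let $\mu_\Lambda$ be the probability measure proportional to $e^{-\lambda M(\Lambda)}\mu_0$. We show in Section \ref{sec:meas} that $\mu_\Lambda$ converges as $\Lambda\uparrow\R^2$ to a Euclidean invariant measure $\mu$. Under $\mu$, the limit \eqref{wick} exists in probability, and the sharp-time fields $\phi_t\in\cS'(\R)$, given by $\la\phi_t,k\ra=\la\phi,\delta_t\otimes k\ra$, are well defined. Let $\nu$ be the law of $\phi_0$, and put $\nu_1=\nu$ and $\nu_2=\mu$.

For $d=1,2$, let $\FC(\R^d)$ be the space of functions on $\cS'(\R^d)$ of the form
\[
F(\xi)=f(\la\xi,k_1\ra,\dots,\la\xi,k_n\ra),\qquad f\in C_b^\infty(\R^n),\quad k_i\in\cS(\R^d).
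\]
We set $DF=\sum_i\partial_if\,k_i$, $D^2F=\sum_{i,j}\partial_i\partial_jf\,k_i\otimes k_j$, and
\begin{equation}\label{defL}
\cL_dF=\frac12\sum_{i,j}\partial_i\partial_jf\,\la k_i,k_j\ra-\frac12\sum_i\partial_if\,\beta^{(d)}_{k_i},
\end{equation}
where
\[
\beta^{(1)}_k=2\la\phi_0,\omega k\ra+\alpha\lambda\,\E^\mu\big[M(e^{-|t|\omega}k)\,\big|\,\phi_0\big],\qquad
\beta^{(2)}_k=\la\phi,Ak\ra+\alpha\lambda M(k).
\]
These are the \emph{Dirichlet operators} of $\nu$ and $\mu$. That is, $\cL_dF\in L^2(\nu_d)$ and
\begin{equation}\label{form}
-\int F'\,\cL_dF\dd\nu_d=\frac12\int\la DF,DF'\ra\dd\nu_d,\qquad F,F'\in\FC(\R^d).
\end{equation}
The operator $\cL_2$ is the generator of \eqref{sqe} on cylinder functions.

Let $\theta$ be the reflection $t\mapsto-t$. The physical Hilbert space $\mathcal H$ is the completion, modulo null vectors, of the square integrable functions of $\phi|_{\{t>0\}}$ for the product $\E^\mu[(\theta F)F']$. Time translation induces the semigroup $e^{-t\mathbf H}$ on $\mathcal H$, and $\mathbf H$ is the \emph{Hamiltonian}.

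\begin{thm}\label{main1}
Let $0<\alpha<\sqrt{8\pi}$ and $\lambda>0$. The map $F\mapsto\E^\mu[F|\phi_0]$ identifies $\mathcal H$ with $L^2(\nu)$. The space $\FC(\R)$ lies in the domain of $\mathbf H$, one has $\mathbf H=-\cL_1$ on it, and $\mathbf H$ is essentially self-adjoint on it.
\end{thm}

\begin{thm}\label{main2}
Let $0<\alpha<\sqrt{8\pi}$ and $\lambda>0$. Then $(\cL_2,\FC(\R^2))$ is essentially self-adjoint in $L^2(\mu)$.
\end{thm}

\begin{cor}\label{maincor}
For $d=1,2$, the operator $(\cL_d,\FC(\R^d))$ is Markov unique. Moreover, for $1\le r\le2$, its closure in $L^r(\nu_d)$ generates a $C_0$-semigroup.
\end{cor}

\begin{rem}
The map $k\mapsto\beta_k^{(d)}$ is continuous from $\cS(\R^d)$ to $L^2(\nu_d)$. Hence the results remain true if the $k_i$ are restricted to a dense subspace of $\cS(\R^d)$, such as $C_c^\infty(\R^d)$.
\end{rem}

\begin{rem}
The proof of Theorem {\rm\ref{main2}} also applies to the operator on the torus considered in {\rm\cite{HKK}}. There the measure has a bounded density with respect to the free field, so no infinite-volume limit is needed. In Sections {\rm\ref{sec:Hardy}} and {\rm\ref{sec:esa}} one uses Fourier series and the trigonometric basis. On the other hand, we use both convexity and monotonicity of the interaction, and we make no claim about the $P(\Phi)_2$ or sinh-Gordon models.
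\end{rem}

\subsection{Notations and preliminaries}\label{sec:not}

Throughout the paper we fix $p\in(1,2\wedge\frac{8\pi}{\alpha^2})$ and set
\[
\zeta=2p-\frac{\alpha^2}{4\pi}p(p-1)=2+(p-1)\Big(2-\frac{\alpha^2p}{4\pi}\Big)>2 .
\]
Unless stated otherwise, constants $c,C$ and those implicit in $\lesssim$ depend only on $\alpha,\lambda,p$ and $\eta$. We use the norm $\|v\|_{H^1}^2=\la v,Av\ra$ and the Banach spaces
\[
\cX=\{\rho\,;\,G\rho\in H^1\cap L^1(\R^2)\},\qquad
\cC=\Big\{\chi\in C(\R^2)\,;\,\sum_{j\in\mathbb Z^2}\sup_{j+[0,1]^2}|\chi|<\infty\Big\}.
\]
The space $C_c^\infty(\R^2)$ is dense in $\cX$ and in $\cC\cap H^1$. For $k\in\cS(\R)$, the map $t\mapsto\delta_t\otimes k$ is continuous into $\cX$.

Let $O$ be an open disc, an open half-plane or $\R^2$, and let $G_O$ be the Dirichlet Green operator of $A$ in $O$. For $\rho\in H^{-1}(\R^2)$ we put
\[
\|\rho\|_O^2=\la\rho,G_O\rho\ra=\sup\{\la\rho,v\ra^2\,;\,v\in H_0^1(O),\ \|v\|_{H^1}\le1\}.
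\]
This quantity increases with $O$. Let $\PP^O$ be the law of the centered Gaussian field $X$ with covariance $G_O$. Let $M_X$ be its Wick exponential, normalized so that $\E M_X({\rm d}z)={\rm d}z$ on $O$. We use the following standard facts.

\begin{prop}[\cite{Kah85,RV10,RV14,Sha16,Ber17}]\label{gmc}
\begin{enumerate}
\item The mollified approximations of $M_X(\chi)$ converge in $L^1$ for bounded $\chi$ with compact support in $O$. The measure $M_X$ has no atoms, and $M_{X+\psi}=e^{\alpha\psi}M_X$ for $\psi\in C_c^\infty(O)$.
\item Let $X^V$ be the orthogonal projection of $X$ on a finite-dimensional subspace $V$ of $H^1_0(O)$. Then
\[
\E[M_X({\rm d}z)|X^V]=\exp\Big(\alpha X^V(z)-\frac{\alpha^2}2\E[X^V(z)^2]\Big){\rm d}z.
\]
\item Let $O=B(z,r)$, and let $S\subset B(z,r/2)$ have diameter at most $\ell$. Then for $k\in\mathbb N$ and $\tau>0$,
\[
\E[M_X(S)^p]\lesssim r^{2p}(\ell/r)^\zeta,\qquad
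\E\exp\big(-\tau r^{-2}M_X(B(z,r/2))\big)\le C_k\tau^{-k}.
\]
\end{enumerate}
\end{prop}

For the massless field in the unit disc, (iii) consists of the multifractal estimate and the finiteness of all negative moments. The general case follows by scaling and Kahane's convexity inequality, because $G_O$ is pointwise smaller than the massless Green function.

For $y\in O\ne\R^2$, let $\varpi_y^O$ be the harmonic measure of $A$ on $\partial O$, so that $G\varpi^O_y=G(y,\cdot)-G_O(y,\cdot)$. Set $\sigma_O^2(y)=(G-G_O)(y,y)$. If $O=B(z,r)$ with $r\le1$, the mass of $\varpi_y^O$ lies in $[1-r^2,1]$. Therefore
\begin{equation}\label{sigma}
\sigma_{B(z,r)}^2(y)=\frac1{2\pi}\log\frac1r+O(1),\qquad|y-z|\le\tfrac78r .
\end{equation}

\section{The $\exp(\Phi)_2$-measure on the plane}\label{sec:meas}

In this section we construct $\mu$ and describe its conditional laws. The arguments are monotonicity arguments of the kind used in the $L^2$-regime in \cite{FP77,Gie83,Zeg84}. We give them because we need the whole $L^1$-regime.

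\subsection{Weighted free fields}

For a nonnegative $w\in L^1(O)$, let $\PP_w=\PP_w^O$ be the probability measure proportional to $e^{-M_X(w)}\PP^O$. We consider random variables
\begin{equation}\label{Theta}
\Theta=f\big(\la X,\rho_1\ra,\dots,\la X,\rho_n\ra,M_X(\chi_1),\dots,M_X(\chi_l)\big),\qquad\rho_i\in H^{-1},\ \chi_j\in L^1(O).
\end{equation}
We call $\Theta$ \emph{increasing} if $\rho_i\ge0$, $\chi_j\ge0$, and $f$ is continuous and nondecreasing in each variable. The derivative $\partial_\psi\Theta$ is defined by the chain rule, with $\partial_\psi\la X,\rho\ra=\la\rho,\psi\ra$ and $\partial_\psi M_X(\chi)=\alpha M_X(\chi\psi)$.

\begin{prop}\label{basic}
Let $0\le w'\le w\in L^1(O)$.
\begin{enumerate}
\item Suppose that the matrix $\Sigma=(\la\rho_i,G_O\rho_j\ra)_{i,j\le n}$ is invertible. Then the law of $(\la X,\rho_i\ra)_{i\le n}$ under $\PP_w$ is the product of $\exp(-\frac12a\cdot\Sigma^{-1}a)$ and a log-concave measure on $\R^n$.
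\item If $\Theta$ is increasing and $\PP^O$-integrable, then $\E_w\Theta\le\E_{w'}\Theta$.
\item If $\psi\in C_c^\infty(O)$, then $\PP_w$ is quasi-invariant under the shift by $\psi$. Moreover, for $f\in C_b^1$,
\[
\E_w[\partial_\psi\Theta]=\E_w\big[\Theta\,\big(\la X,A\psi\ra+\alpha M_X(w\psi)\big)\big].
\]
\end{enumerate}
\end{prop}

The proof is in the Appendix. By (i) and the Brascamp--Lieb inequality \cite{BL76}, for $f\in C_b^1(\R^n)$,
\begin{equation}\label{BL}
{\rm Var}_w\,f(\la X,\rho_1\ra,\dots,\la X,\rho_n\ra)\le\E_w\Big\|\sum_i\partial_if\,\rho_i\Big\|_O^2 .
\end{equation}
The same inequality bounds the variance of $\la X,\rho\ra$ under each exponential tilt of its law. This gives
\begin{equation}\label{subG}
\E_w\exp\big(\la X,\rho\ra-\E_w\la X,\rho\ra\big)\le\exp\big(\tfrac12\|\rho\|_O^2\big).
\end{equation}
By (ii), $\E_wM_X({\rm d}z)=n_w(z)\,{\rm d}z$ with $0\le n_w\le n_{w'}\le1$. Take $\Theta=1$ in (iii) and let $\psi$ approximate $G_O\rho$. Whenever $G_O\rho$ is bounded, we obtain
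\begin{equation}\label{mean}
\E_w\la X,\rho\ra=-\alpha\int_O(G_O\rho)\,w\,n_w\dd z .
\end{equation}
Thus the mean of $X$ is $-u_w$, where $u_w:=\alpha G_O(wn_w)$. By (ii) again,
\begin{equation}\label{umon}
0\le u_{w'}\le u_w\qquad\text{a.e.}
\end{equation}
If $w$ is locally bounded, $u_w$ is continuous in $O$.

\subsection{Infinite-volume limit and Markov property}

The measure $\mu_\Lambda$ is $\PP^{\R^2}_{\lambda\mathbf 1_\Lambda}$. By \eqref{subG}, \eqref{mean} and density,
\begin{equation}\label{expbd}
\E^{\mu_\Lambda}e^{\la\phi,\rho\ra}\le\exp\big(\alpha\lambda\|(G\rho)_-\|_{L^1}+\tfrac12\la\rho,G\rho\ra\big),\qquad\rho\in\cX .
\end{equation}
Take finitely many nonnegative $\rho_i\in L^1\cap L^2$. The laws of $(\la\phi,\rho_i\ra)_i$ under $\mu_\Lambda$ are tight by \eqref{expbd}, and they decrease stochastically in $\Lambda$ by Proposition \ref{basic}(ii). Hence they converge along the directed set of bounded $\Lambda$. Such $\rho_i$ span a dense subspace of $\cX$, so by \eqref{expbd} all finite-dimensional distributions of $(\la\phi,\rho\ra)_{\rho\in\cX}$ converge.

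By Minlos' theorem the limit is a measure $\mu$ on $\cS'(\R^2)$. It is Euclidean invariant by construction. It satisfies \eqref{expbd}, which defines $\la\phi,\rho\ra$ for $\rho\in\cX$ by continuity in every $L^r(\mu)$, $r<\infty$. It also satisfies Proposition \ref{basic}(i) with $O=\R^2$ and $\rho_i\in\cX$, because log-concavity survives weak limits \cite{Bor74}.

Let $O$ be a disc or a half-plane, and let $\cF(O^c)$ be generated by the $\la\phi,\rho\ra$ with $\rho\in\cX$ supported in $O^c$. We decompose $\phi=X_O+h_O$ in $O$, and introduce a weight $w_O$, by
\[
\la X_O,\rho\ra=\la\phi,AG_O\rho\ra,\qquad h_O(y)=\la\phi,\varpi_y^O\ra,\qquad
w_O=\lambda\exp\Big(\alpha h_O-\frac{\alpha^2}2\sigma_O^2\Big).
\]
The function $h_O$ is $\cF(O^c)$-measurable and solves $Ah_O=0$ in $O$. Since $\varpi^O_y\ge0$, \eqref{expbd} gives
\begin{equation}\label{Ew}
\E^{\mu_\Lambda}w_O(y)\le\lambda,\qquad\E^\mu w_O(y)\le\lambda .
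\end{equation}

\begin{prop}\label{gibbs}
\begin{enumerate}
\item If $O$ is a disc, the conditional law of $X_O$ under $\mu$ given $\cF(O^c)$ is $\PP^O_{w_O}$.
\item If $O=\{t>0\}$, the conditional law of $\phi|_O$ under $\mu$ given $\cF(O^c)$ depends only on $\phi_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Under $\mu_0$, the field $X_O$ has the law $\PP^O$ and is independent of $\cF(O^c)$. Also $\lambda M=w_OM_{X_O}$ on $O$, and $M|_{O^c}$ is $\cF(O^c)$-measurable. So under $\mu_\Lambda$ the conditional law of $X_O$ is $\PP_w$ with $w=w_O\mathbf 1_\Lambda$.

Let $\Theta=f(\la X,\rho_1\ra,\dots,\la X,\rho_n\ra)$ with $f\in C_b^1$ and $\rho_i\in C_c^\infty(O)$, and put $\bar\rho=\|\nabla f\|_\infty\sum_i|\rho_i|$. Both $\la X,\bar\rho\ra+\Theta$ and $\la X,\bar\rho\ra-\Theta$ are increasing. Let $K\subset O\cap\Lambda$ be compact and $w'=w_O\mathbf 1_K$. By Proposition \ref{basic}(ii), \eqref{mean} and $n_w\le n_{w'}\le1$,
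\[
|\E_w\Theta-\E_{w'}\Theta|\le\alpha\int_O(G_O\bar\rho)(wn_w-w'n_{w'})\dd z\le\alpha\int_{O\setminus K}(G\bar\rho)\,w_O\dd z .
\]
By \eqref{Ew}, the $\mu_\Lambda$-expectation of the right-hand side is at most $\varepsilon_K:=\alpha\lambda\int_{O\setminus K}G\bar\rho\dd z$.

Now $\E_{w'}\Theta=v_K(h_O)$, where $v_K$ is a bounded continuous function on $C(K)$ that does not depend on $\Lambda$. The laws of $h_O$ in $C(K)$ are tight, by \eqref{expbd} and interior estimates for $Ah=0$. We test against bounded continuous cylinder functions generating $\cF(O^c)$ and let $\Lambda\uparrow\R^2$. This gives
\[
\big\|\E^\mu[\Theta(X_O)|\cF(O^c)]-v_K(h_O)\big\|_{L^1(\mu)}\le\varepsilon_K ,
\]
and $\varepsilon_K\to0$ as $K\uparrow O$. For a disc, $w_O\in L^1(O)$ almost surely by \eqref{Ew}, so $v_K(h_O)\to\E_{w_O}\Theta$. For the half-plane, $h_O=e^{-t\omega}\phi_0$ is a function of $\phi_0$.
\end{proof}

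By (i), the limit \eqref{wick} exists in $\mu$-probability and equals $\lambda^{-1}w_OM_{X_O}$ in each disc $O$. From $n_w\le1$ and \eqref{Ew} we get $\E^\mu M({\rm d}z)\le{\rm d}z$.

\subsection{Integration by parts}

We call $\Theta$ \emph{admissible} if it has the form \eqref{Theta} with $(\phi,M)$ in place of $(X,M_X)$, where $\rho_i\in\cX$, $\chi_j\in\cC$, and $f$ is smooth with all derivatives of polynomial growth. For $\psi\in\cC\cap H^1$ we set
\[
b_\psi=\la\phi,A\psi\ra+\alpha\lambda M(\psi).
\]
If $\Theta$ is admissible, so are $b_\psi\Theta$ and $\partial_\psi\Theta$.

\begin{prop}\label{ibp}
Admissible variables have all moments under $\mu$. If $\Theta$ is admissible and $\psi\in\cC\cap H^1$, then $\E^\mu[\partial_\psi\Theta]=\E^\mu[b_\psi\Theta]$.
\end{prop}

\begin{proof}
Let $O=B(z,1)$, $S=B(z,1/2)$ and $w=w_O$. By Jensen's inequality,
\[
\E_we^{M_X(w\mathbf 1_S)}=\Big(\E_{w\mathbf 1_{O\setminus S}}e^{-M_X(w\mathbf 1_S)}\Big)^{-1}\le\exp\int_Sw\dd y .
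\]
Thus $\lambda M(S)-\int_Sw_O$ has an exponential upper tail. The variable $\int_Sw_O$ has all moments by \eqref{expbd}. By translation invariance, $\|M(\chi)\|_{L^r(\mu)}\le C_r\|\chi\|_{\cC}$ for all $r<\infty$. This proves the first claim.

For $\psi\in C_c^\infty$ and $f\in C_b^\infty$, the formula follows from Propositions \ref{gibbs}(i) and \ref{basic}(iii), applied in a disc containing the support of $\psi$. The moment bounds allow us to pass to general $f$ and $\psi$.
\end{proof}

\section{Wick exponentials under arbitrary boundary conditions}\label{sec:KO}

The following theorem is the main result of this section. Its point is that the right-hand side is deterministic and scale invariant.

\begin{thm}\label{KO}
Let $B=B(z,r)$ with $r\le1/2$, and let $S\subset B(z,r/4)$ be a Borel set of diameter at most $\ell$. Then, $\mu$-almost surely,
\[
\E^\mu\big[M(S)^p\,\big|\,\cF(B^c)\big]\lesssim(\ell/r)^\zeta .
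\]
\end{thm}

\subsection{Two estimates in smaller discs}

We first show that a weight above the natural scale lowers the mean of the field by a definite amount.

\begin{lem}\label{push}
There is a constant $\tau_*$ with the following property. Let $O=B(y,\delta)$ with $\delta\le1$, and let $w\in L^1(O)$ satisfy $w\ge\tau_*\delta^{-2}\mathbf 1_{B(y,\delta/2)}$. Then $u_w\ge4$ a.e.\ on $B(y,\delta/2)$.
\end{lem}

\begin{proof}
Put $w_s=e^s\delta^{-2}\mathbf 1_{B(y,\delta/2)}$ and $\Psi(s)=-\log\E e^{-M_X(w_s)}$. Then $\Psi'(s)=\int w_sn_{w_s}$. Jensen's inequality gives $\Psi(0)\le\pi/4$, and Proposition \ref{gmc}(iii) gives $\Psi(s)\ge ks-\log C_k$. So for each $k$ there is $s_k$, independent of $\delta$, such that $\Psi'(s)\ge k/2$ for some $s\in[0,s_k]$.

We have $G_O\ge c>0$ on $B(y,\delta/2)^2$. For this value of $s$ we therefore get $u_{w_s}\ge c\alpha k/2$ on $B(y,\delta/2)$. Choose $k\ge8/(c\alpha)$ and $\tau_*=e^{s_k}$, and use \eqref{umon}.
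\end{proof}

By Proposition \ref{gibbs}(i), it suffices to prove Theorem \ref{KO} in the following setting, which we keep for the rest of the section. We fix a solution $h$ of $Ah=0$ in $B$ for which $w=\lambda\exp(\alpha h-\frac{\alpha^2}2\sigma_B^2)$ is integrable. We consider $\phi=X+h$ and $M=\lambda^{-1}wM_X$ under $\PP_w^B$. No constant will depend on $h$. The mean $m=h-u_w$ of $\phi$ is continuous in $B$.

For a disc $B'=B(y,\delta)\subset B(z,7r/8)$, define functions on $B'$ by
\[
h'=h+\la X,\varpi^{B'}_\cdot\ra,\qquad w'=\lambda\exp\Big(\alpha h'-\frac{\alpha^2}2\sigma_{B'}^2\Big),\qquad\bar h=\E_wh'=\int m\dd\varpi_\cdot^{B'}.
\]
By the Markov property of $\PP^B$, the conditional law of $X'=\phi-h'$ given the field outside $B'$ is $\PP^{B'}_{w'}$, and $\lambda M=w'M_{X'}$ on $B'$. In particular, with $u_{w'}$ computed in $B'$,
\begin{equation}\label{mdec}
m=\bar h-\E_w[u_{w'}]\le\bar h\qquad\text{a.e.\ in }B'.
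\end{equation}

\begin{lem}\label{fluc}
Let $Y=\sup_{B(y,\delta/2)}|h'-\bar h|$. Then, for all $a\ge0$,
\[
\E_we^{aY}\le2\exp\big(Ca^2(1+\log(r/\delta))\big).
\]
In particular, $\PP_w(Y\le\log(r/\delta)+C_1)\ge1/2$ for some constant $C_1$.
\end{lem}

\begin{proof}
The function $|h'-\bar h|$ is subharmonic, so $Y$ is at most nine times its average over $B(y,3\delta/4)$. For $y'$ in that disc, \eqref{sigma} gives
\[
\|\varpi_{y'}^{B'}\|_B^2=\sigma_{B'}^2(y')-\sigma_B^2(y')\lesssim1+\log(r/\delta).
\]
The first claim follows from Jensen's inequality and \eqref{subG}. The second follows from Markov's inequality with $a=1/C$.
\end{proof}

\subsection{A Keller--Osserman bound}

Define $q>0$ by $\alpha q=2+\alpha^2/4\pi$.

\begin{prop}\label{meanbd}
One has $m\le q\log(1/r)+C$ on $B(z,3r/4)$.
\end{prop}

\begin{proof}
For a constant $T>0$ put
\[
s(\delta)=q\log(1/\delta)+\log(r/\delta)+T .
\]
We claim that, if $T$ is large, every disc $B'=B(y,\delta)\subset B(z,7r/8)$ satisfies
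\begin{equation}\label{claim}
m(y)\ge s(\delta)-1\quad\Longrightarrow\quad\max_{\partial B'}m>s(\delta).
\end{equation}

Write $s=s(\delta)$, and suppose that $m(y)\ge s-1$ and $m\le s$ on $\partial B'$. Let $e(y')\in[1-\delta^2,1]$ be the mass of $\varpi^{B'}_{y'}$. Then $se-\bar h$ is a nonnegative solution of $Av=0$ in $B'$. By \eqref{mdec} and continuity, its value at $y$ is at most $1$. Harnack's inequality gives $\bar h\ge(1-\delta^2)s-C$ on $B(y,\delta/2)$. Since $\delta\le r\le1/2$, we have $\delta^2s\le T/4+C$. By Lemma \ref{fluc}, with probability at least $1/2$,
\[
h'\ge q\log(1/\delta)+\tfrac34T-C\qquad\text{on }B(y,\delta/2).
\]
On this event, \eqref{sigma} and the choice of $q$ give $w'\ge ce^{3\alpha T/4}\delta^{-2}$ on $B(y,\delta/2)$. We fix $T$ so that $ce^{3\alpha T/4}\ge\tau_*$. Then Lemma \ref{push} and \eqref{mdec} give $m\le\bar h-2\le s-2$ a.e.\ on $B(y,\delta/2)$. Since $m$ is continuous, this contradicts $m(y)\ge s-1$. Hence \eqref{claim} holds.

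Let $\delta_j=\delta_0e^{-j/(q+1)}$, where $\delta_0=c'r$ is chosen so that $\sum_{j\ge0}\delta_j=r/8$. Then $s(\delta_{j+1})=s(\delta_j)+1$. Suppose that $m(y_0)\ge s(\delta_0)-1$ for some $y_0\in B(z,3r/4)$. Repeated use of \eqref{claim} yields points $y_{j+1}\in\partial B(y_j,\delta_j)$ with $m(y_{j+1})\ge s(\delta_{j+1})-1$. They all lie in $B(z,7r/8)$, where $m$ is bounded, and yet $m(y_j)\to\infty$. This is impossible. Hence $m<s(\delta_0)-1=q\log(1/r)+C$ on $B(z,3r/4)$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{KO}]
Take $B'=B(z,r/2)$. Proposition \ref{meanbd} gives $\bar h\le q\log(1/r)+C$. By \eqref{sigma}, it follows that $w'\lesssim r^{-2}e^{\alpha Y}$ on $B(z,r/4)$. By Propositions \ref{basic}(ii) and \ref{gmc}(iii),
\[
\E^{B'}_{w'}[M_{X'}(S)^p]\le\E^{B'}[M_{X'}(S)^p]\lesssim r^{2p}(\ell/r)^\zeta .
\]
Therefore $\E_w[M(S)^p]\lesssim(\ell/r)^\zeta\,\E_we^{p\alpha Y}$. The last expectation is bounded by Lemma \ref{fluc}.
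\end{proof}

\section{A Hardy type inequality}\label{sec:Hardy}

From now on $\E$ denotes expectation under $\mu$. In this section we estimate $\E M(g^2)$ for random functions $g$ that may be correlated with $M$. We consider finite sums
\begin{equation}\label{simple}
g(z)=\sum_if_i(\la\phi,\rho_1\ra,\dots,\la\phi,\rho_l\ra)\,\psi_i(z),\qquad f_i\in C_b^1(\R^l),\quad\psi_i\in\cC\cap H^1,
\end{equation}
where the $\rho_j\in\cX$ satisfy $\sup_{z\in\R^2,\,r\le1}r^{-1}\|\rho_j\|^2_{B(z,r)}<\infty$. We write
\[
Dg(z)=\sum_{i,j}\partial_jf_i\,\psi_i(z)\,\rho_j\in\cX .
\]

\begin{thm}\label{hardy}
For every $g$ of the form \eqref{simple},
\[
\E M(g^2)\lesssim\E\|g\|_{H^1}^2+\E\int_{\R^2}\sum_{n\ge0}4^n\|Dg(z)\|_{B(z,2^{-n})}^2\dd z .
\]
\end{thm}

\begin{proof}
For $n\ge3$, let $\cD_n$ be the set of dyadic squares of side $2^{-n}$. For $Q\in\cD_n$, let $B_Q$ be the concentric disc of radius $2^{2-n}$, and let $\E_Q=\E[\,\cdot\,|\cF(B_Q^c)]$. If $Q'\subset Q$, then $B_{Q'}\subset B_Q$, and so $\cF(B_Q^c)\subset\cF(B_{Q'}^c)$.

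Put $\eta_n=\eta^{2^{-n}}$ and $g_2=0$. For $n\ge3$ and $Q\in\cD_n$, define
\[
g_n=\E_Q[\eta_n*g]\ \text{ on }Q,\qquad d_Q=\sup_Q|g_n-g_{n-1}|,\qquad\Gamma_n^2=\sum_{Q\in\cD_n}\E d_Q^2 .
\]
The variable $d_Q$ is $\cF(B_Q^c)$-measurable.

\medskip\noindent{\bf(1) Almost orthogonality of the scales.}
Let $a_Q=\E_QM(Q)$. Theorem \ref{KO} gives $a_Q\le C$. We now interpolate, as in \cite{HKK}, between this bound and the moment of order $p$. For $Q\in\cD_n$ and $Q'\in\cD_{n+k}$ with $Q'\subset Q$, a second use of Theorem \ref{KO} gives
\begin{equation}\label{interp}
\E_Q[a_{Q'}^2]\le C^{2-p}\,\E_Q[a_{Q'}^p]\le C^{2-p}\,\E_Q[M(Q')^p]\lesssim2^{-k\zeta}.
\end{equation}
Both $d_Q$ and $d_{Q'}$ are $\cF(B_{Q'}^c)$-measurable, and each $Q$ contains $4^k$ squares $Q'$. We sum over all such pairs and use the Cauchy--Schwarz inequality and \eqref{interp}:
\begin{align*}
\sum_{Q'\subset Q}\E[d_Qd_{Q'}M(Q')]&=\sum_{Q'\subset Q}\E[d_Qd_{Q'}a_{Q'}]\\
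&\le\Gamma_{n+k}\Big(\sum_{Q'\subset Q}\E\big[d_Q^2\,\E_Q[a_{Q'}^2]\big]\Big)^{1/2}
\lesssim2^{-k(\zeta-2)/2}\,\Gamma_n\Gamma_{n+k}.
\end{align*}
We have $|g_N|\le\sum_{n=3}^N\sum_{Q\in\cD_n}d_Q\mathbf 1_Q$. Since $M\ge0$ and $\zeta>2$, it follows that
\begin{equation}\label{step1}
\sup_N\E M(g_N^2)\lesssim\sum_{n\ge3}\Gamma_n^2 .
\end{equation}

\medskip\noindent{\bf(2) The sum of the $\Gamma_n^2$.}
By the Cauchy--Schwarz inequality, $\Gamma_3^2\lesssim\E\|g\|_{L^2}^2$. Let $n\ge4$, and let $\hat Q$ be the parent of $Q\in\cD_n$. On $Q$,
\begin{equation}\label{split}
g_n-g_{n-1}=\E_Q\big[(\eta_n-\eta_{n-1})*g\big]+\E_Q\big[\eta_{n-1}*(g-\E_{\hat Q}g)\big].
\end{equation}
By Jensen's inequality we may drop the outer $\E_Q$ when we estimate $\E d_Q^2$.

For the first term we use the rescaled Sobolev inequality
\[
\sum_{Q\in\cD_n}\sup_Q|v|^2\lesssim4^n\|(1-4^{-n}\triangle)v\|_{L^2}^2 .
\]
Since $\eta$ is smooth and radial, the Fourier transform of $(1-4^{-n}\triangle)(\eta_n-\eta_{n-1})$ at frequency $\xi$ is $O(1\wedge4^{-n}|\xi|^2)$. Moreover, $\sum_n4^n(1\wedge4^{-n}|\xi|^2)^2\lesssim|\xi|^2$. So the first term of \eqref{split} contributes at most $C\E\|g\|_{H^1}^2$ to $\sum_n\Gamma_n^2$.

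For the second term, note that $\eta_{n-1}(z-\cdot)$ is supported in $B_{\hat Q}$ when $z\in Q$. We apply \eqref{BL} conditionally, which is allowed by Proposition \ref{gibbs}(i):
\begin{align*}
\E\sup_Q\big|\eta_{n-1}*(g-\E_{\hat Q}g)\big|^2
&\lesssim4^n\int_{B_{\hat Q}}\E|g(y)-\E_{\hat Q}g(y)|^2\dd y\\
&\le4^n\int_{B_{\hat Q}}\E\|Dg(y)\|_{B_{\hat Q}}^2\dd y .
\end{align*}
If $y\in B_{\hat Q}$, then $B_{\hat Q}\subset B(y,2^{4-n})$. The discs of one generation have bounded overlap. Summing over $Q$ and $n$, we find that $\sum_n\Gamma_n^2$ is bounded by a constant times the right-hand side of the theorem.

\medskip\noindent{\bf(3) The limit $N\to\infty$.}
In this step the constants may depend on $g$. On $Q\in\cD_N$,
\[
g_N-g=\sum_i(\E_Qf_i)(\eta_N*\psi_i-\psi_i)+\sum_i(\E_Qf_i-f_i)\psi_i .
\]
The first sum tends to zero uniformly. For the second, recall that $f_i$ is Lipschitz. The conditional form of \eqref{subG} and the assumption on the $\rho_j$ give $\|f_i-\E_Qf_i\|_{L^r(\mu)}\le C_r2^{-N/2}$ for all $r<\infty$. Theorem \ref{KO} with radius $1/2$ gives $\|M(Q)\|_{L^p(\mu)}\lesssim2^{-N\zeta/p}$. For a bounded set $K$, H\"older's inequality yields
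\[
\sum_{Q\in\cD_N,\ Q\cap K\neq\emptyset}\E\big[|f_i-\E_Qf_i|^2M(Q)\big]\le C_K4^N2^{-N}2^{-N\zeta/p}.
\]
This tends to zero because $\zeta>2>p$. Hence $\E M(\mathbf 1_K|g_N-g|^2)\to0$. We insert this in \eqref{step1} and let $K\uparrow\R^2$.
\end{proof}

To treat $d=1$ and $d=2$ together, we define $J:\cS(\R^d)\to\cX$ and $\Pi:\cS(\R^d)\to\cC\cap H^1$, and an operator $\Sigma$ on $L^2(\R^d)$, as follows:
\[
\begin{array}{llll}
d=1:\quad&Jk=\delta_0\otimes k,\quad&\Pi k=e^{-|t|\omega}k,\quad&\Sigma=(2\omega)^{-1},\\[2pt]
d=2:&Jk=k,&\Pi k=k,&\Sigma=A^{-1}.
\end{array}
\]
In both cases,
\begin{equation}\label{JPi}
\la Jk,\Pi k'\ra=\la k,k'\ra,\qquad A\Pi k=J\Sigma^{-1}k .
\end{equation}
Consequently $\|\Pi k\|_{H^1}^2=\la k,\Sigma^{-1}k\ra$ and $\la Jk,GJk\ra=\la k,\Sigma k\ra$. We regard $F\in\FC(\R^d)$ as the function $f(\la\phi,Jk_1\ra,\dots,\la\phi,Jk_n\ra)$ of $\phi$, and we set
\[
\mathcal N(F)=\E\|D^2F\|_{L^2(\R^d\times\R^d)}^2+\E\la DF,\Sigma^{-1}DF\ra .
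\]

\begin{cor}\label{hess}
For $d=1,2$ and $F\in\FC(\R^d)$, one has $\E M\big((\Pi DF)^2\big)\lesssim\mathcal N(F)$.
\end{cor}

\begin{proof}
For $v\in H_0^1(B(z,r))$, integration by parts and the Poincar\'e inequality give
\[
\int\frac{v(y)^2}{|y-z|}\dd y+\int v(0,x)^2\dd x\lesssim\|v\|_{L^2}\|\nabla v\|_{L^2}\lesssim r\|\nabla v\|_{L^2}^2 .
\]
By duality, for $k\in\cS(\R^2)$ and $k\in\cS(\R)$ respectively,
\begin{equation}\label{dual}
\|k\|^2_{B(z,r)}\lesssim r\int_{|y-z|<r}|y-z|\,k(y)^2\dd y,\qquad
\|\delta_0\otimes k\|^2_{B(z,r)}\lesssim r\int_{|(0,x)-z|<r}k(x)^2\dd x .
\end{equation}
In particular, $g=\Pi DF$ has the form \eqref{simple}. It remains to bound the integral in Theorem \ref{hardy} by $C\|D^2F\|_{L^2}^2$. We use $\sum_n2^n\mathbf 1_{\{a<2^{-n}\}}\le2/a$ for $a>0$.

If $d=2$, then $Dg(z)=D^2F(z,\cdot)$. By \eqref{dual}, the sum over $n$ is at most $C\|D^2F(z,\cdot)\|_{L^2}^2$, and we integrate in $z$.

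If $d=1$, put $\kappa_x=D^2F(\cdot,x)$. Then $Dg(z)=\delta_0\otimes k$ with $k(x)=\Pi\kappa_x(z)$. By \eqref{dual} and the fractional Hardy inequality \cite[Theorem 2.57]{BCD11}, the integral is at most a constant times
\[
\int_\R\int_{\R^2}\frac{|\Pi\kappa_x(z)|^2}{|z-(0,x)|}\dd z\dd x\lesssim\int_\R\|\Pi\kappa_x\|^2_{H^{1/2}(\R^2)}\dd x .
\]
The Fourier transform of $e^{-|t|\omega}$ in $t$ is $2\omega/(\tau^2+\omega^2)$, and $\int_\R\omega^2(\tau^2+\omega^2)^{-3/2}\dd\tau=2$. Hence $\|\Pi\kappa\|_{H^{1/2}(\R^2)}\lesssim\|\kappa\|_{L^2(\R)}$, which finishes the proof.
\end{proof}

\section{Essential self-adjointness of the Dirichlet operators}\label{sec:esa}

In this section we prove the following theorem, which contains Theorem \ref{main2}.

\begin{thm}\label{esa}
For $d=1,2$, the operator $(\cL_d,\FC(\R^d))$ is essentially self-adjoint in $L^2(\nu_d)$.
\end{thm}

We fix $d$ and write $\cL=\cL_d$. Let $\mathcal G$ be generated by the $\la\phi,Jk\ra$, $k\in\cS(\R^d)$, and identify $L^2(\nu_d)$ with $L^2(\mathcal G,\mu)$. Its norm is denoted by $\|\cdot\|$. By \eqref{JPi}, we have $\beta_k^{(d)}=\E[b_{\Pi k}|\mathcal G]$ and $\partial_{\Pi k}F=\la DF,k\ra$. Hence Proposition \ref{ibp} gives $\cL F\in L^2(\nu_d)$ and \eqref{form}.

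\subsection{Finite-dimensional projections}

Let $(e_i)_{i\ge1}$ enumerate an inhomogeneous Meyer wavelet basis of $L^2(\R^d)$. This is an orthonormal basis of real Schwartz functions. For each $s\in\R$, the $H^s$-norm is equivalent to a weighted $\ell^2$-norm of the coefficients \cite{Mey92}. So the orthogonal projections $P_N$ on $V_N={\rm span}\{e_1,\dots,e_N\}$ are uniformly bounded on $H^{-d/2}(\R^d)$, that is,
\begin{equation}\label{stab}
\la P_Nk,\Sigma P_Nk\ra\lesssim\la k,\Sigma k\ra .
\end{equation}
Put $\xi_i=\la\phi,Je_i\ra$, $\psi_i=\Pi e_i$ and $\mathcal G_N=\sigma(\xi_1,\dots,\xi_N)$. Since ${\rm Var}\la\phi,Jk\ra\le\|k\|_{L^2}^2$, the $\sigma$-fields $\mathcal G_N$ generate $\mathcal G$ up to null sets.

\begin{lem}\label{marg}
The law of $(\xi_1,\dots,\xi_N)$ has a density $e^{-U_N}$ with $U_N\in C^\infty(\R^N)$, and $\partial_iU_N(\xi)=\E[b_{\psi_i}|\mathcal G_N]$. There is $c>0$, independent of $N$, such that for all $k=\sum_{i\le N}a_ie_i$,
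\[
a\cdot\nabla^2U_N\,a\ge c\,\la k,\Sigma^{-1}k\ra\qquad\text{everywhere on }\R^N.
\]
\end{lem}

\begin{proof}
We have $\partial_{\psi_i}\xi_j=\delta_{ij}$. Repeated use of Proposition \ref{ibp} shows that all distributional derivatives of the law are finite measures. So the law has a smooth density.

By Propositions \ref{gibbs}(i) and \ref{basic}(iii), $\mu$ is quasi-invariant under shifts in $C_c^\infty(\R^2)$. Since the $Je_i$ are linearly independent, these shifts induce all translations of $\R^N$. Hence the density is positive almost everywhere. It is log-concave, so it is positive everywhere. The formula for $\partial_iU_N$ follows from Proposition \ref{ibp}.

Proposition \ref{basic}(i) for $\mu$ gives $\nabla^2U_N\ge\Sigma_N^{-1}$, where $\Sigma_N=(\la e_i,\Sigma e_j\ra)_{i,j\le N}$. Finally,
\[
a\cdot\Sigma_N^{-1}a=\sup_{k'\in V_N\setminus\{0\}}\frac{\la k,k'\ra^2}{\la k',\Sigma k'\ra}\ge c\,\la k,\Sigma^{-1}k\ra,
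\]
where we took $k'=P_N\Sigma^{-1}k$ and used \eqref{stab}.
\end{proof}

Let $\mathcal T_N$ be the set of functions $F=f(\xi_1,\dots,\xi_N)$ with $f\in C_c^\infty(\R^N)$. By Lemma \ref{marg},
\[
\cL^{(N)}F:=\E[\cL F|\mathcal G_N]=\tfrac12(\triangle f-\nabla U_N\cdot\nabla f),\qquad F\in\mathcal T_N .
\]

\begin{prop}\label{reverse}
There is a constant $C$, independent of $N$, such that $\|\cL F\|\le C\|\cL^{(N)}F\|$ for all $F\in\mathcal T_N$.
\end{prop}

\begin{proof}
The integrated Bochner identity on $\R^N$ and Lemma \ref{marg} give
\begin{equation}\label{lower}
4\|\cL^{(N)}F\|^2=\sum_{i,j}\E(\partial_i\partial_jf)^2+\E[\nabla f\cdot\nabla^2U_N\nabla f]\gtrsim\mathcal N(F).
\end{equation}

On admissible variables, put $\partial_i^*=-\partial_{\psi_i}+b_{\psi_i}$. By Proposition \ref{ibp}, this is the adjoint of $\partial_{\psi_i}$. The commutator $\partial_{\psi_j}\partial_i^*-\partial_i^*\partial_{\psi_j}$ is multiplication by
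\[
\partial_{\psi_j}b_{\psi_i}=\la A\psi_i,\psi_j\ra+\alpha^2\lambda M(\psi_i\psi_j).
\]
Let $R=\sum_i\partial_i^*(\partial_if)$. Then $\cL F=-\frac12\E[R|\mathcal G]$. Integrating by parts twice, we obtain
\begin{align*}
4\|\cL F\|^2\le\E R^2&=\sum_{i,j}\E\big[\partial_jf\;\partial_{\psi_j}\partial_i^*(\partial_if)\big]\\
&=\sum_{i,j}\E(\partial_i\partial_jf)^2+\sum_{i,j}\E\big[\partial_if\,\partial_jf\,\partial_{\psi_j}b_{\psi_i}\big]\\
&=\mathcal N(F)+\alpha^2\lambda\,\E M\big((\Pi DF)^2\big).
\end{align*}
By Corollary \ref{hess}, this is at most $C\mathcal N(F)$. Together with \eqref{lower}, this proves the claim.
\end{proof}

\subsection{Proofs of Theorem \ref{esa} and Corollary \ref{maincor}}

\begin{proof}[\bfseries Proof of Theorem \ref{esa}]
By \eqref{form}, $\cL$ is symmetric and nonpositive. It suffices to show that the range of $1-\cL$ is dense. Let $v\in L^2(\nu_d)$ be orthogonal to this range, and put $v_N=\E[v|\mathcal G_N]$. For $F\in\mathcal T_N$,
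\[
\E[v_N(1-\cL^{(N)})F]=\E[v_N(1-\cL)F]=\E[(v_N-v)(1-\cL)F]=\E[(v-v_N)\cL F].
\]
Since $\cL^{(N)}$ is nonpositive, $\|\cL^{(N)}F\|\le\|(1-\cL^{(N)})F\|$. Proposition \ref{reverse} therefore gives
\[
\big|\E[v_N(1-\cL^{(N)})F]\big|\le C\|v-v_N\|\,\|(1-\cL^{(N)})F\| .
\]
For smooth $U$, the operator $\triangle-\nabla U\cdot\nabla$ on $C_c^\infty(\R^N)$ is essentially self-adjoint in $L^2(e^{-U})$; see \cite[Section 3.2]{BGL14}. Hence $(1-\cL^{(N)})\mathcal T_N$ is dense in $L^2(\mathcal G_N,\mu)$, and so
\[
\|v_N\|\le C\|v-v_N\| .
\]
By martingale convergence, $v_N\to v$ in $L^2$. Thus $v=0$.
\end{proof}

\begin{proof}[\bfseries Proof of Corollary \ref{maincor}]
There is only one self-adjoint extension. It is the generator of the Dirichlet form obtained by closing \eqref{form}, and this gives Markov uniqueness. Its semigroup acts as a $C_0$-contraction semigroup on $L^r(\nu_d)$. For $r\le2$, the generator in $L^r$ extends $\cL$, and $(1-\cL)\FC(\R^d)$ is dense in $L^r$ because it is dense in $L^2$. So $\FC(\R^d)$ is a core for that generator.
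\end{proof}

\section{Relation with the Hamiltonian}\label{sec:Ham}

In this section we prove Theorem \ref{main1}. After Theorem \ref{esa}, it remains to identify $\mathcal H$ and to show that $\mathbf H$ extends $-\cL_1$.

\begin{lem}\label{dynkin}
For $F,F'\in\FC(\R)$ and $t>0$,
\[
\E\big[F'(\phi_0)\big(F(\phi_t)-F(\phi_0)\big)\big]=\int_0^t\E\big[F'(\phi_0)\,\cL_1F(\phi_s)\big]\dd s .
\]
\end{lem}

\begin{proof}
Write $F=f(\la\cdot,k_1\ra,\dots,\la\cdot,k_n\ra)$, and let $\cL^{\rm free}$ be the operator \eqref{defL} with $d=1$ and $\lambda=0$. The measure $\mu_0$ is the law of $\phi_t=\int_{-\infty}^te^{-(t-s)\omega}\dd W_s$, where $W$ is a cylindrical Brownian motion on $L^2(\R)$. By It\^o's formula,
\begin{equation}\label{ito}
F(\phi_t)-F(\phi_0)-\int_0^t\cL^{\rm free}F(\phi_s)\dd s=\int_0^t\la DF(\phi_s),{\rm d}W_s\ra .
\end{equation}
Let $M^\varepsilon$ be the approximation in \eqref{wick}, and put $\chi_{s,i}(\tau,\cdot)=\mathbf 1_{\{\tau>s\}}e^{-(\tau-s)\omega}k_i$. At a time $s>0$ and in the direction $k_i$, the Malliavin derivative of $M^\varepsilon(\Lambda)$ is $\alpha M^\varepsilon(\mathbf 1_\Lambda\,\eta^\varepsilon*\chi_{s,i})$, and that of $F'(\phi_0)$ is zero.

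We multiply \eqref{ito} by $F'(\phi_0)e^{-\lambda M^\varepsilon(\Lambda)}$ and use the duality between the stochastic integral and the Malliavin derivative. Then we let $\varepsilon\to0$, using Proposition \ref{gmc}(i). The result is
\begin{multline}\label{cut}
\E^{\mu_\Lambda}\big[F'(\phi_0)(F(\phi_t)-F(\phi_0))\big]\\
=\int_0^t\E^{\mu_\Lambda}\Big[F'(\phi_0)\Big(\cL^{\rm free}F(\phi_s)-\alpha\lambda\sum_i\partial_if(\phi_s)\,M(\mathbf 1_\Lambda\chi_{s,i})\Big)\Big]{\rm d}s .
\end{multline}

Next we let $\Lambda\uparrow\R^2$. The terms without $M$ converge by \eqref{expbd}. Put $\Theta=F'(\phi_0)\partial_if(\phi_s)$. For $\chi\in C_c^\infty$ and large $\Lambda$, Propositions \ref{basic}(iii) and \ref{ibp} give
\[
\alpha\lambda\,\E^{\mu_\Lambda}[\Theta M(\mathbf 1_\Lambda\chi)]=\E^{\mu_\Lambda}\big[\partial_\chi\Theta-\Theta\la\phi,A\chi\ra\big]\longrightarrow\alpha\lambda\,\E[\Theta M(\chi)].
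\]
The intensity of $M$ is at most ${\rm d}z$ under $\mu_\Lambda$ and under $\mu$, so this convergence extends to all $\chi\in L^1(\R^2)$. The integrand in \eqref{cut} is bounded uniformly in $s$ and $\Lambda$. Hence \eqref{cut} holds for $\mu$, without the factor $\mathbf 1_\Lambda$.

Finally, Proposition \ref{gibbs}(ii) and invariance under translation and reflection give
\[
\E\big[M(\chi_{s,i})\,\big|\,\cF(\{\tau\le s\})\big]=\E[M(\chi_{s,i})|\phi_s]=\tfrac12\E\big[M(e^{-|\tau-s|\omega}k_i)\,\big|\,\phi_s\big].
\]
After this substitution, the expression in the large parentheses in \eqref{cut} becomes $\cL_1F(\phi_s)$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{main1}]
We follow Nelson's construction \cite{Nel73}. Let $F,F'$ be square integrable functions of $\phi|_{\{t>0\}}$. By Proposition \ref{gibbs}(ii) and reflection invariance,
\[
\E[(\theta F)F']=\E\big[\E[F|\phi_0]\,\E[F'|\phi_0]\big].
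\]
So $F\mapsto\E[F|\phi_0]$ is an isometry from $\mathcal H$ into $L^2(\nu)$. Since $t\mapsto\la\phi_t,k\ra$ is continuous in $L^2(\mu)$, the field $\phi_0$ is a function of $\phi|_{\{t>0\}}$. Hence the isometry is onto. It carries $e^{-t\mathbf H}$ to the operator $F\mapsto\E[F(\phi_t)|\phi_0]$.

Lemma \ref{dynkin} now reads
\[
e^{-t\mathbf H}F-F=\int_0^te^{-s\mathbf H}\cL_1F\dd s,\qquad F\in\FC(\R).
\]
Thus $F$ lies in the domain of $\mathbf H$, and $\mathbf HF=-\cL_1F$. By Theorem \ref{esa} with $d=1$, $\mathbf H$ is the closure of $-\cL_1$.
\end{proof}

\appendix
\section{Log-concavity and monotonicity}

In this appendix we prove Proposition \ref{basic}. Let $V_1\subset V_2\subset\cdots$ be finite-dimensional subspaces of $H^1_0(O)$ with dense union. Put $X_j=X^{V_j}$ and $M_j=\E[M_X|X_j]$, which is given explicitly by Proposition \ref{gmc}(ii). By martingale convergence, $\la X_j,\rho\ra\to\la X,\rho\ra$ and $M_j(\chi)\to M_X(\chi)$, almost surely and in $L^1$.

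\begin{proof}[\bfseries Proof of (i)]
Take $V_1={\rm span}\{G_O\rho_i\}$. The variable $M_j(w)$ is a convex function of $X_j$. By Pr\'ekopa's theorem \cite{Pre73}, $\E[e^{-M_j(w)}|X_1]$ is a log-concave function of $X_1$. These functions converge in $L^1$ to $\E[e^{-M_X(w)}|X_1]$, which therefore has a log-concave version.
\end{proof}

\begin{proof}[\bfseries Proof of (ii)]
We use a ferromagnetic lattice approximation, as in \cite{GRS75}, chosen so that martingale convergence applies. By approximation, we may assume that $f$ is bounded and that $w'$ is continuous with compact support in $O$.

Consider the equilateral triangulation of mesh $2^{-j}$. Let $V_j$ be spanned by those piecewise affine hat functions $\varphi_v$ that are supported in $O\cap B(0,j)$. These spaces are nested, and their union is dense. Write $X_j=\sum_va_v\varphi_v$. The Gaussian vector $(a_v)$ has the precision matrix $\la\varphi_v,A\varphi_{v'}\ra$. Its off-diagonal entries equal $-1/\sqrt3+O(4^{-j})$ for neighbouring vertices, and vanish otherwise.

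For a triangle $T$, put $m_T=M_j(w'\mathbf 1_T)$. Let $\kappa=1/(8\alpha^2)$ and
\[
I_j=\kappa\sum_T\log(1+m_T/\kappa).
\]
The variable $m_T$ depends only on the $a_v$ at the vertices of $T$. It satisfies $\partial_{a_v}m_T\ge0$ and $\partial_{a_v}\partial_{a_{v'}}m_T\le\alpha^2m_T$. An edge lies in two triangles, so $\partial_{a_v}\partial_{a_{v'}}I_j\le2\kappa\alpha^2=1/4$ for neighbours. This derivative vanishes for all other pairs $v\ne v'$.

Consequently, for large $j$, the law of $(a_v)$ weighted by $e^{-I_j}$ has a density whose logarithm has nonnegative mixed second derivatives. It therefore satisfies the FKG inequality \cite{KR80}. Let $\Theta_j$ be $\Theta$ with $(X_j,M_j)$ in place of $(X,M_X)$. It is nondecreasing in each $a_v$, while $e^{-M_j(w-w')}$ is nonincreasing. Thus, under $\PP^O$,
\begin{equation}\label{fkg}
\E\big[\Theta_je^{-M_j(w-w')-I_j}\big]\,\E\big[e^{-I_j}\big]\le\E\big[\Theta_je^{-I_j}\big]\,\E\big[e^{-M_j(w-w')-I_j}\big].
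\end{equation}

Almost surely, $w'M_j$ converges weakly to $w'M_X$, which has no atoms. Hence $\max_Tm_T\to0$, and
\[
0\le M_j(w')-I_j\le\frac1{2\kappa}M_j(w')\max_Tm_T\longrightarrow0 .
\]
Letting $j\to\infty$ in \eqref{fkg} gives $\E_w\Theta\le\E_{w'}\Theta$.
\end{proof}

\begin{proof}[\bfseries Proof of (iii)]
By the Cameron--Martin formula and Proposition \ref{gmc}(i), the law of $X+s\psi$ under $\PP_w$ has the density
\[
\exp\Big(s\la X,A\psi\ra-\frac{s^2}2\|\psi\|_{H^1}^2+M_X\big(w(1-e^{-\alpha s\psi})\big)\Big)
\]
with respect to $\PP_w$. We differentiate $\E_w\Theta(X+s\psi)$ at $s=0$. Dominated convergence applies, because $\E_we^{M_X(w)}<\infty$ and $\PP_w$ has a bounded density with respect to $\PP^O$.
\end{proof}

\end{document}
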